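# Necklace splitting with $k$ thieves is PPA-$k$-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that necklace splitting with $k$ thieves is PPA-$k$-hard for every $k\ge2$. Together with the known upper bounds, this shows that it is PPA-$p$-complete when $k$ is a power of a prime $p$, and PPA-$k$-complete under Turing reductions for every $k$. The same holds for consensus $1/k$-division with constant error. Previously these results were known only for $k=2$.

## 1. Introduction

In **$k$-Necklace-Splitting** we are given an open necklace with beads of $n$ colours. The number of beads of each colour is divisible by $k$. We must make at most $(k-1)n$ cuts and distribute the pieces among $k$ thieves so that every colour is shared equally.

In **$\varepsilon$-Consensus-$1/k$-Division**, the colours are $n$ piecewise-constant probability densities on an interval. With the same number of cuts, each thief must receive $1/k\pm\varepsilon$ of each density. Both problems always have solutions, by Alon's theorem [1].

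### Previous results

The complexity of finding a solution is a question going back at least to Papadimitriou [2].

- For $k=2$, Filos-Ratsikas and Goldberg proved PPA-completeness [3]. Hardness persists with $n^{1-c}$ extra cuts [4] and with constant error [5].
- For $k\ge3$, both problems lie in PPA-$p$ when $k$ is a power of the prime $p$. They lie in PPA-$k$ under Turing reductions for all $k$ [6].
- The strongest lower bound I know for $k\ge 3$ is PPAD-hardness of consensus $1/3$-division with inverse-exponential error [4].

Filos-Ratsikas and Goldberg conjectured PPA-$p$-completeness for $p$ thieves (see [6, §1]). Hardness is listed as open in [6] for every odd prime, and in [7] for general $k$.

### New results

**Theorem 1.** Fix $k\ge2$ and a prime $p\mid k$. Then $k$-Necklace-Splitting is PPA-$p$-hard under polynomial-time many-one reductions. So is $\varepsilon_k$-Consensus-$1/k$-Division, for some constant $\varepsilon_k>0$. Both statements remain true with $(k-1)n+n^{1-c}$ cuts, for every fixed $c>0$.

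A problem that is PPA-$p$-hard for all primes $p\mid k$ is PPA-$k$-hard [7, 8]. With the upper bounds of [6], we obtain the following.

**Corollary 2.** Both problems are PPA-$k$-hard for every $k\ge2$. They are PPA-$p$-complete when $k$ is a power of $p$, and PPA-$k$-complete under Turing reductions for every $k$.

Throughout, $k$ and $p$ are fixed. The reduction uses finitely many fixed gadgets, whose existence we prove by compactness. We do not estimate $\varepsilon_k$.

### The idea

With three or more thieves, a solution can choose which thieves are adjacent. For example, if thieves 1 and 3 never share a cut, their fairness equations involve disjoint sets of cut positions. A simulated circuit then splits into parts that cannot communicate.

We overcome this by adapting the *averaging agent* of Segal-Halevi and Nitzan [9]. In their reduction from exact division to fair division among families, one extra agent, who averages the others, constrains all of them at once. Our extra agent averages the initial segments of many other agents. It contributes only $k-1$ cuts, yet it forces the groups of thieves that can behave as a single family to form a hierarchy (§3). Information can be passed down any such hierarchy (§4), and this suffices to simulate a counting argument modulo $p$ (§§5–7).

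We also borrow three other ideas: averaging over copies to suppress faults [3, 10], Gray codes to contain ambiguous bits [11], and the polygon form of the Borsuk–Ulam theorem [6]. We prove the versions we need.

## 2. Signed instances

Vector norms are maximum norms. For $v\in\mathbb R^k$ and nonempty $A\subseteq[k]$, put
$$v(A)=\sum_{a\in A}v_a,\qquad u_A=\mathbf 1_A/|A|,\qquad u=u_{[k]},\qquad \pi_Av=v\cdot\mathbf 1_A-v(A)u_A,$$
where $v\cdot\mathbf 1_A$ is the coordinatewise product. Let $W=\{v:v([k])=0\}$. For a partition $P$ of $[k]$, let
$$W_P=\{v:v(Q)=0\text{ for all }Q\in P\}.$$
Evaluation on $A$ and congruence modulo $W_P$ apply to tuples componentwise. "Equivariant" refers to permutations of the thieves unless stated otherwise.

A *division* gives each thief $a$ a finite union of intervals $X_a$. A *cut* is a point where the owner changes. A real step function $\rho$ defines a *signal*
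$$\langle\rho\rangle=\sum_a\Big(\int_{X_a}\rho\Big)(e_a-u)\in W,\qquad |\langle\rho\rangle|\le\|\rho\|_1 .$$

A *signed instance* consists of $n$ equations $\langle\rho_i\rangle=0$. An *$\varepsilon$-solution* is a division with at most $(k-1)n$ cuts that satisfies every equation to within $\varepsilon$.

**Proposition 3.** For some constant $\varepsilon>0$, finding an $\varepsilon$-solution is PPA-$p$-hard. This holds even when each $\rho_i$ is a sum of boundedly many integer translates of functions from a fixed finite list, on an interval of polynomial length.

*Proof of Theorem 1 from Proposition 3.* After halving $\varepsilon$, we may replace the listed functions by rational step functions close to them in $L^1$. Assume $\varepsilon\le1$, and let the integer $H\ge1$ bound all $\|\rho_i\|_1$.

For each $i$, take a new unit interval $J_i$ and the two nonnegative densities $\rho_i^\pm+2kH\mathbf 1_{J_i}$. Suppose all $2n$ densities are divided fairly to within $\varepsilon/2$, using at most $2n(k-1)$ cuts. Every thief must own part of every $J_i$, so each $J_i$ contains at least $k-1$ cuts. The division of the original interval is therefore an $\varepsilon$-solution. Normalising the densities changes the error by a constant factor. This proves the statement for consensus division.

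For necklaces, let $Q$ be a constant common denominator of the values and breakpoints of the unnormalised densities. Divide the interval into cells of length $1/L$, where $Q\mid L$. In a cell where density $i$ has value $t$, put $kQt$ beads of colour $i$. Given a splitting, assign each cell to the owner of its first bead, and attach empty cells to a neighbour. This adds no cuts and changes the ownership of beads in only $O(n)$ cells. The error is $O(n/L)$, so a polynomial $L$ suffices.

For extra cuts, we follow [4] and concatenate $C$ copies of an $n$-colour instance, with disjoint colours. Choose a polynomial $C$ with $(Cn)^{1-c}<C$. Then some copy contains at most $(k-1)n$ cuts. ∎

The rest of the paper proves Proposition 3. We begin with two elementary tools.

**Reading cuts.** If a cut $c$ has owner $a$ on its left and $a'$ on its right, put $d_c=e_a-e_{a'}$. Let $G$ be continuous and piecewise linear on an interval, and zero at its ends. Summation by parts gives
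$$\langle G'\rangle=\sum_c G(\text{position of }c)\,d_c. \tag{1}$$

**Homes.** A *home* is a unit interval $J$ with an equation $\langle\mathbf 1_J\rangle=v$, where the signal $v$ always satisfies $|v|\le1/(8k^2)$. Its $k$ equal subintervals are its *slots*.

For small $\varepsilon$, every thief owns part of $J$, so $J$ contains at least $k-1$ cuts. If it contains exactly $k-1$, its successive owners $a_1,\dots,a_k$ are distinct, and its $j$th cut is at
$$j/k+v(\{a_1,\dots,a_j\})+O(\varepsilon). \tag{2}$$

A home with $v=0$ is a *frame*. In a frame with $k-1$ cuts, $k\langle\mathbf 1_{\text{slot }j}\rangle=e_{a_j}-u+O(\varepsilon)$.

## 3. An averaging agent forces a hierarchy

A *hierarchy* is a collection of nonempty subsets of $[k]$, including $[k]$ and all singletons, in which any two sets are nested or disjoint. The *children* of a member are the maximal members properly contained in it.

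We use two immediate facts. First, in any hierarchy, telescoping gives
$$v=\sum_{A\text{ child of }C}v(A)(u_A-u_C)\qquad(v\in W). \tag{3}$$
Second:

> **(L)** Suppose a hierarchy contains all classes of a partition $P$. If a member $C$ lies in no single class, then $C$ and its children are unions of classes.

A cut is *internal* to $A$ if both of its owners lie in $A$.

**Lemma 4.** There are step functions $\mu=(\mu_1,\dots,\mu_r)$ on an interval $J$ with the following properties. The set $\Omega$ of divisions with at most $r(k-1)$ cuts and $\langle\mu\rangle=0$ is finite, and every $\omega\in\Omega$ satisfies:

**(a)** It has exactly $r(k-1)$ cuts, and their positions $\tau_c$ are not breakpoints of $\mu$. The linear map
$$M_\omega:t\mapsto\Big(\sum_c\mu_i(\tau_c)\,t_c\,d_c\Big)_{i\le r}$$
is an isomorphism onto $W^r$.

**(b)** The nonempty sets $A$ with exactly $r(|A|-1)$ internal cuts form a hierarchy $\mathcal T_\omega$.

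We call the sets in (b) *tight*.

*Proof.* Let $N=3k^2$, $r=N+1$ and $J=[0,N]$. Start with the indicators of the $N$ unit intervals. Add the averaging agent, whose density is the indicator of the union of their first slots. Perturb each of these $r$ functions by a small step function $\theta_i$ on the grid of mesh $1/(4rk^2)$.

(a) In a fair division, each thief owns length at least $1/(2k)$, in at most $rk$ pieces. So each thief owns a whole grid cell.

Classify divisions by their sequence of owners and by the grid point or open cell containing each cut. There are finitely many types. Each type is parametrised by an open convex set of dimension at most $r(k-1)$, on which $\langle\mu\rangle$ is affine.

Varying $\theta_i$ on a cell owned by $a$ moves $\langle\mu_i\rangle$ in direction $e_a-u$, and these directions span $W$. Hence, for every type in which each thief owns a cell, $\langle\mu\rangle$ is a submersion as a function of $\theta$ and the cut positions. By the parametric transversality theorem, for almost every $\theta$, zero is a regular value on all these types. Since $\dim W^r=r(k-1)$, this gives (a), with at most one solution per type.

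(b) Singletons and $[k]$ are tight. Suppose that, for a sequence $\theta\to0$ satisfying (a), two fixed intersecting sets $A,A'$ are both tight in some solution. A subsequence of these solutions converges to a fair division for $\theta=0$. The limit has:

- at most $r(k-1)$ cuts;
- at most $r(k-|A|)$ cuts not internal to $A$;
- at most $r(k-|A'|)$ cuts not internal to $A'$.

For the last two bounds, merge the set into one thief and note that the number of cuts cannot increase in a limit.

Every thief appears in each unit interval. Each unit interval therefore contains at least $k-1$, $k-|A|$ and $k-|A'|$ cuts of these three kinds. As $r=N+1$, all three bounds are equalities in all but at most $3(k-1)$ unit intervals. Where equality holds, each thief owns one slot, and each of $A,A'$ occupies consecutive slots.

Take $a\in A\cap A'$. The averaging agent requires $a$ to own length $N/k^2=3$ of the first slots. The first slots of the exceptional intervals have total length less than $3$. So $a$ comes first in some non-exceptional interval. There $A$ and $A'$ are both initial segments, so they are nested. Thus (b) holds for all sufficiently small $\theta$ satisfying (a). ∎

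Fix this *gadget*. Choose $\kappa>0$ so that the distinct points among the breakpoints, the endpoints and all cut positions in $\Omega$ have disjoint closed $\kappa$-neighbourhoods. By compactness, there is $\alpha>0$ such that:

> **(S)** Every division of $J$ with at most $r(k-1)$ cuts and $|\langle\mu\rangle|\le2\alpha$ arises from a unique $\omega\in\Omega$ by moving its cuts by a vector $t$ with $|t|<\kappa$. Moreover, $\langle\mu\rangle=M_\omega t$.

Indeed, as the error tends to zero, every limit of such divisions lies in $\Omega$, and by (a) no cut disappears in the limit.

Decrease $\alpha$ so that $|M_\omega^{-1}v|<\kappa$ whenever $|v|\le2\alpha$. Define linear functionals $\ell_{c,i}$ on $W$ by
$$(M_\omega^{-1}v)_c=\sum_i\ell_{c,i}(v_i).$$

## 4. Computing with an unknown hierarchy

A *flag* of a hierarchy is a triple $(A,C,E)$ in which $A$ is a child of $C$, and $E$ is a child of some member containing $C$, possibly $C$ itself. An *elementary function* of $x\in W^q$ and a hierarchy $\mathcal T$ is
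$$f(x,\mathcal T)=\sum_{\text{flags of }\mathcal T}g_{A,C,E}\big(x(A),x(C),x(E)\big)\,(u_A-u_C).$$
Here the real functions $g_{A,C,E}$ are continuous and depend only on the $S_k$-orbit of the triple. Elementary functions are equivariant. By (3), using the flags with $E=A$, they include all linear combinations of the inputs.

### 4.1 One gadget

**Lemma 5.** Let $X\subset W^q$ be a finite set, each element of which begins with $(e_1-u,\dots,e_k-u)$. Suppose $q$ input signals always have norm at most $H$. Then there are equations $\langle\mu_i\rangle=R_i$, for $i\le r$, and $\eta>0$ with the following properties whenever the equations hold to within $\eta$.

1. $J$ contains at least $r(k-1)$ cuts.
2. Each elementary $f$ has an output signal supported in $J$. If $J$ contains exactly $r(k-1)$ cuts and the inputs are within $\eta$ of $x\in X$, this signal equals $f(x,\mathcal T_\omega)$, with $\omega$ given by (S).

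Each $R_i$ is a linear combination of the inputs and of signals supported in $J$. The construction depends only on $X$ and $H$.

*Proof.* We consider only signals of the kind just described, and regard the inputs as arbitrary vectors of norm at most $H$.

Fix $R$ with $\sup|R|<\alpha$. Say that a signal *computes* $h:X\times\Omega\to W$ if there are $\eta\in(0,\alpha)$ and $C$ such that the following holds for all $\eta'\le\eta$. Whenever

- $J$ has at most $r(k-1)$ cuts,
- $|\langle\mu\rangle-R|\le\eta$, and
- the inputs are within $\eta'$ of $x\in X$,

the signal is within $C\eta'$ of $h(x,\omega)$. The computable functions form a vector space. It contains the input coordinates, and hence all constants.

Call $(R,h_1,\dots,h_r)$ *admissible* if $\sup|R|<\alpha$, $\max_i|h_i|<\alpha$, and each $R_i$ computes $h_i$. The zero choice is admissible. For $s=(x,\omega)$ and a cut $c$ of $\omega$, define the *nominal position*
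$$\operatorname{pos}(s,c)=\tau_c+\sum_i\ell_{c,i}(h_i(s)).$$
By (S), the actual cut is within $O(\eta)$ of this point. Equal nominal positions have equal $\tau_c$.

Choose an admissible tuple that maximises the number of distinct nominal positions. Assertion 1 follows from (S). For assertion 2 we need two facts.

**(i)** *For every real function $g$ on nominal positions, $s\mapsto\sum_cg(\operatorname{pos}(s,c))d_c$ is computed exactly by a signal supported in $J$.*

To see this, apply (1) with $G$ constant on fixed disjoint neighbourhoods of the nominal positions.

**(ii)** *If $\operatorname{pos}(s,c)=\operatorname{pos}(s',c')$, then $\ell_{c,i}(h(s))=\ell_{c',i}(h(s'))$ for every computable $h$ and every $i$.*

Suppose not, and let the signal $S$ compute $h$. Replace $(R_i,h_i)$ by $(R_i+\lambda S,\ h_i+\lambda h)$ for a small $\lambda>0$. As $S$ is bounded, the new equations to within $\eta/2$ imply the old ones to within $\eta$. So the new tuple is admissible. It separates the two positions and merges no others, contradicting maximality.

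Now fix $s=(x,\omega)$ and $s'=(x',\omega')$, and consider the subspace
$$K=\{h(s)-h(s'):h\text{ computable}\}.$$
Match a cut of $\omega$ with a cut of $\omega'$ when their nominal positions agree. Let $U$ be the set of unmatched cuts of $\omega$.

By (i), $d_c\in K$ for $c\in U$, and $d_c-d_{c'}\in K$ for matched cuts. By (ii) applied to constants, matched cuts have $\ell_{c,i}=\ell_{c',i}$. By (ii) again, these functionals vanish on $K$. Hence
$$K^r\subseteq M_\omega(\mathbb R^U)\subseteq\big(\operatorname{span}\{d_c:c\in U\}\big)^r\subseteq K^r .$$

Regard the cuts in $U$ as edges on $[k]$, and let $P$ be the partition into connected components. The inclusions show that
$$K=W_P,\qquad |U|=r\dim K=\sum_{Q\in P}r(|Q|-1).$$
Since $M_\omega$ is injective, no set $Q$ has more than $r(|Q|-1)$ internal cuts. So every class of $P$ is tight, and $U$ consists of all cuts internal to classes.

The same holds for $\omega'$, with the same $P$. Matched cuts join the same two classes, because $d_c-d_{c'}\in W_P$. Thus a union of classes is tight in $\omega$ if and only if it is tight in $\omega'$. Also $x\equiv x'\pmod{W_P}$.

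It follows that
$$f(x,\mathcal T_\omega)-f(x',\mathcal T_{\omega'})\in K.$$
Indeed, a flag whose $C$ lies in a class contributes a vector of $W_P$. By (L), the other flags and their contributions are identical on the two sides.

Consequently,
$$g(\operatorname{pos}(s,c))=\mu_1(\tau_c)\,\ell_{c,1}\big(f(x,\mathcal T_\omega)\big)$$
is a well-defined function of the nominal position. The signal given by (i) is the first component of $M_\omega M_\omega^{-1}(f,0,\dots,0)$, which is $f$. ∎

### 4.2 Tolerating extra cuts

Let $\mathcal D$ be the simplex of probability distributions on hierarchies. For $w\in\mathcal D$, let $w(A)$, $w(A,C)$ and $w(A,C,E)$ be the probabilities that $A$ is a member, that $A$ is a child of $C$, and that $(A,C,E)$ is a flag.

Let $\mathcal M$ be the smallest set of functions $W^q\times\mathcal D\to W$ that contains the $q$ input coordinates and is closed under the operations
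$$(h_1,\dots,h_j)\longmapsto\sum_{\mathcal T}w_{\mathcal T}\,f(h_1,\dots,h_j,\mathcal T),\qquad f\text{ elementary}. \tag{4}$$
It is a vector space of continuous equivariant functions. A *program* is a finite tuple from $\mathcal M$.

A *block* is a home or a gadget, placed on its own interval. Its *quota* is $k-1$ times its number of equations. It is *overfull* if its interior contains more cuts than its quota.

**Lemma 6.** Fix a program $\Gamma$ and constants $\delta,H_0,D>0$. There is a finite system of blocks, called a *module*, with the following properties whenever its equations hold to within a small enough $\varepsilon$.

1. Every block contains at least its quota of cuts.
2. If at most $D$ blocks are overfull and the input value $x$ has $|x|\le H_0$, then the output is within $\delta$ of $\Gamma(x,w)$ for some $w\in\mathcal D$.

The step functions defining the output do not depend on the input signals. The coefficients in the equations, and $\varepsilon$, depend on the input signals only through a bound on their $L^1$ norms.

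*Proof.* Write $\Gamma$ as a sequence of $s$ operations (4), using elementary functions $f_1,\dots,f_s$. Choose an integer $L$ so that, for $|x|\le H_0$, the inputs and all intermediate values have norm at most $L/k-1$. Let $\gamma$ be a small reciprocal of an integer.

We use $N$ copies of the following unit. Let $y_j$ be the average of their $j$th output signals. Each copy has:

- a private frame;
- a rounding home for each $v\in\{x_1,\dots,x_q,y_1,\dots,y_s\}$;
- one gadget, which reads the frame and the rounded signals and outputs $f_1,\dots,f_s$.

*Rounding.* Give each copy a continuous piecewise-linear staircase $\varphi:\mathbb R\to[-L,L]$. It is monotone, constant on each side outside $[-L,L]$, and satisfies $|\varphi(t)-t|\le\gamma$ on $[-L,L]$. It takes values in $\gamma\mathbb Z$ except on short ramps. Choose the ramps of different copies to have disjoint $\zeta$-neighbourhoods, for some $\zeta>0$.

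The home for $v$ has equation $\langle\mathbf 1_J\rangle=\lambda v$, with $\lambda$ small. Read it using (1), with
$$G(j/k+\lambda t)=\varphi(t)\qquad\text{for }1\le j<k,\ |\lambda t|\le1/(4k),$$
and interpolate linearly elsewhere. Then $\|G'\|_1=O(kL)$, independently of $N$ and $\lambda$.

Call a copy *bad* if it has an overfull block, or if some number $v(S)$, $S\subseteq[k]$, is within $\zeta$ of one of its ramps. At most $D+2^k(q+s)$ copies are bad.

In a good copy, for $\varepsilon\ll\lambda\zeta$, (2) shows that the rounded signal is $\sum_j\varphi(v(S_j))d_j$. Here $S_j$ is the set of the first $j$ owners, and $d_j$ belongs to the $j$th cut. This vector lies in a fixed finite $S_k$-invariant subset of $W$. Since $v=\sum_jv(S_j)d_j$, it is within $2\gamma$ of $v$ whenever $|v|\le L/k$.

*Evaluation.* Rename the thieves by their order in the private frame of a good copy. Lemma 5 then applies. By equivariance, in the original names the copy evaluates every $f_j$ on its rounded inputs, using a single hierarchy.

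Let $w$ be the empirical distribution of these hierarchies over the good copies. The outputs of bad copies are bounded independently of $N$. Since $f_j$ uses only $x,y_1,\dots,y_{j-1}$, induction and uniform continuity show that each $y_j$ is within $\delta$ of its intended value, provided $\gamma$ is small and then $N$ is large.

Choose $\lambda$ next and $\varepsilon$ last. Neither choice affects the step functions defining the outputs. Assertion 1 holds by Lemma 5 and the basic property of homes. ∎

### 4.3 What programs can compute

Fix an integer $D\ge1$ and let $I=[2D+1]\times[k]$. A *source* is an array $x=(x_i)_{i\in I}$ of probability vectors in $\mathbb R^k$ with at least $D+1$ exact rows. A row is *exact* if it is a permutation of $(e_1,\dots,e_k)$. For any two sources, some row is exact in both. Programs receive $x_i$ in the form $x_i-u$.

A *state* is a triple $z=(x,y,w)$, where $x$ is a source, $y$ is a tuple of further inputs in $W$, and $w\in\mathcal D$. Two states *agree above* a partition $P$ if:

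1. some row is exact and identical in $x$ and $x'$;
2. $x\equiv x'$ and $y\equiv y'\pmod{W_P}$;
3. every class of $P$ belongs to every hierarchy in the supports of $w$ and $w'$;
4. $w(A,C)=w'(A,C)$ whenever $A$ is a union of classes.

A function $f$ of states is *top-down* if $f(z)\equiv f(z')\pmod{W_P}$ whenever $z,z'$ agree above $P$.

**Lemma 7.** Let $Z$ be a compact $S_k$-invariant set of states. Let $f:Z\to W^j$ be continuous, equivariant and top-down. For every $\delta>0$ there are a program $\Gamma$ and $\eta>0$ such that $|\Gamma(\tilde z)-f(z)|\le\delta$ whenever $\tilde z$ is within $\eta$ of $z\in Z$.

*Proof.* We may take $j=1$. By continuity of programs and compactness, it suffices to approximate $f$ uniformly on $Z$.

Suppose $z,z'$ satisfy condition 1, and put $K=\{h(z)-h(z'):h\in\mathcal M\}$.

*Claim: $K=W_P$ for a partition $P$ above which $z,z'$ agree.*

The numbers $(e_a-u)(A)$, for $a\in[k]$, determine a nonempty set $A$. Using the common row, an elementary function can therefore single out any one triple $(A,C,E)$ in both states. So, for every $h\in\mathcal M$ and continuous $\varphi$,
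$$\Big[w(A,C,E)\,\varphi\big(h(z)(E)\big)-w'(A,C,E)\,\varphi\big(h(z')(E)\big)\Big](u_A-u_C)\in K. \tag{5}$$

Fix a hierarchy in either support. Call a member *active* if it has a child $E$ with $v(E)\ne0$ for some $v\in K$. Let $P$ consist of the maximal active members and the singletons outside them.

Suppose $C$ lies in an active member with witnessing child $E$. In (5), we can choose $h$ and $\varphi$ so that either term survives alone. Hence $u_A-u_C\in K$ for every child $A$ of $C$. By (3), $W_P\subseteq K$. Conversely, each class of $P$ is $[k]$ or a child of an inactive member, so $K\subseteq W_P$.

Thus $P$ is determined by $K$ and does not depend on the chosen hierarchy. This gives condition 3. Condition 2 holds because the inputs lie in $\mathcal M$. For condition 4, take $E=A$ and $\varphi=1$ in (5), and evaluate on $A$, using $(u_A-u_C)(A)\neq0$. This proves the claim.

Now consider the functions $(z,A)\mapsto h(z)(A)$, for $h\in\mathcal M$, on the compact space of pairs with $z\in Z$ and $A\ne\emptyset$. Suppose they do not separate $(z,A)$ from $(z',A')$. By equivariance, we may permute the thieves in $(z',A')$ so that condition 1 holds. The common row forces $A=A'$, and then $v(A)=0$ for all $v\in K$. By the claim, $f(z)-f(z')\in K$. Hence $f(z)(A)=f(z')(A')$.

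By the Stone–Weierstrass theorem, $f(z)(A)$ is uniformly approximated by a polynomial in finitely many of the functions $h(z)(A)$. Finally, (3) gives
$$f(z)=\sum_{A,C}w(A,C)\,f(z)(A)\,(u_A-u_C).$$
Substituting the polynomial into this formula gives an element of $\mathcal M$. ∎

## 5. A noisy circuit for counting modulo $p$

We reduce from the following problem. We are given a partition of $\{0,\dots,N-1\}$, with $N\equiv1\pmod p$ written in binary, into parts of size $p$ or $1$. A circuit computes the part containing a given element. **Find a singleton.**

This problem is PPA-$p$-hard. In the complete problem Partition-mod-$p$ [7, Theorem 1], a circuit defines a map on a base set whose size is not divisible by $p$. Every element outside the cycles of length $p$ is a solution. Declare these elements to be singletons, and take fewer than $p$ disjoint copies to arrange $N\equiv1$.

In a *cyclic circuit*, each wire holds a vector in $[0,1]^{\mathbb Z_p}$. A *gate* is a continuous map from tuples of vectors in $\mathbb R^{\mathbb Z_p}$ to tuples of wire values that commutes with the cyclic shift. The wiring is acyclic. In a *$\beta$-evaluation*, each gate is applied exactly to a perturbation of its inputs of size at most $\beta$.

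A *ray* is a vector $re_g$ with $r\in[0,1]$ and $g\in\mathbb Z_p$. Let $\Sigma_j$ be the set of $j$-tuples of rays in which at least one ray has $r=1$.

**Lemma 8.** There are a finite set of gates and $\beta>0$, depending only on $p$, with the following property. For each fixed $q$, one can construct in polynomial time a cyclic circuit with $q$ inputs, two outputs and some marked groups of wires. In every $\beta$-evaluation in which some input is a standard basis vector, either

- the outputs lie in $\Sigma_2$, or
- at some coordinate, a marked group consists of bits spelling a singleton.

*Proof.* Let $\operatorname{cl}(t)=\min(1,\max(0,t))$.

**Step 1: an angle on a rectangle.** For $s\in[0,p]$, $h\in[0,1]$ and each part $Q$, put
$$f_Q(s)=\sum_{j\in Q}\operatorname{cl}(Ns/p-j)-\mathbf 1_{|Q|=p}\sum_{g=0}^{p-1}\operatorname{cl}\big(N(s-g)-\min Q\big),$$
$$\theta(s,h)=\sum_Q\big(1-\operatorname{cl}(Nh-\min Q)\big)f_Q(s)\ \in\mathbb R/\mathbb Z .$$
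Write $\{s\}$ for the fractional part of $s$. The function $\theta$ has the following properties.

- It is $O(N^2)$-Lipschitz, and $\theta(s,1)=0$.
- We have
$$\theta(s,0)=Ns/p-\sum_{|Q|=p}\operatorname{cl}(N\{s\}-\min Q).$$
So $\theta(\cdot,0)$ is well defined on $\mathbb R/p\mathbb Z$, and $\theta(s+1,0)=\theta(s,0)+1/p$.
- We have $f_Q(0)=0$, while $f_Q(p)$ is $1$ for singletons and $0$ otherwise. Hence $\theta(0,h)=\theta(p,h)$ unless $\lfloor Nh\rfloor$ is a singleton.
- It is computable in polynomial time at rational points. Only the parts containing $\lfloor Nh\rfloor$, $\lfloor Ns/p\rfloor$ or $\lfloor N\{s\}\rfloor$ can contribute a non-integer.

**Step 2: an angle on $\Sigma_3$.** For $y=(r_1e_{g_1},r_2e_{g_2},r_3e_{g_3})\in\Sigma_3$, put
$$h=\operatorname{cl}\big(2-2\max(r_1,r_2)\big),\qquad s=g_1+[g_2-g_1]\frac{r_2}{r_1+r_2},$$
$$\Theta(y)=g_3/p+\theta([s-g_3],h).$$
Here $[\cdot]$ is the representative modulo $p$ in $[0,p)$. If $h=1$, the last term is zero and $s$ is not needed.

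The value does not depend on $g_j$ when $r_j=0$. For $j=3$, this is because $r_3=0$ forces $h=0$. Shifting $y$ adds $1/p$ to $\Theta$.

A *face* of $\Sigma_3$ is obtained by fixing $g_1,g_2,g_3$. If $y,y'$ lie in one face and $|y-y'|\le1/4$, then
$$\operatorname{dist}(\Theta(y),\Theta(y'))=O(N^2)|y-y'|\quad\text{unless $\lfloor Nh(y)\rfloor$ is a singleton.} \tag{6}$$
Indeed, either both heights equal $1$, or both points have $r_1+r_2\ge1/4$, where $s$ is Lipschitz. In the latter case, move first around the circle $\mathbb R/p\mathbb Z$ at height $h(y)$, and then vertically.

**Step 3: digitising.** Take three wires with values in $\Sigma_3$. Let $T:\mathbb R\to[0,1]$ be continuous, equal to $1$ on $[0.3,0.7]$ and to $0$ outside $(0.1,0.9)$. From each wire $v_1$, form wires $v_{j+1}=T(v_j)$ coordinatewise, up to $v_\ell$, where $\ell=2\log_2N+O(1)$.

Make $30p$ *readers*. Each applies to all these wires a threshold function that rises from $0$ to $1$ on a short interval. Choose the intervals and $\beta\le0.01$ so that their $\beta$-neighbourhoods are disjoint and lie in $(0.4,0.6)$.

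Consider one of the $3p$ scalar coordinates. If $v_j\in[0.4,0.6]$, then the later values are exactly $1,0,0,\dots$. So at most one $v_j$ lies in this range. All readers obtain the same bits from the other values, and all but at most one reader obtain a bit from this one.

The resulting words are either all equal or have the forms
$$\sigma\,0\,10\cdots0\qquad\text{and}\qquad\sigma\,1\,10\cdots0,$$
where the final suffix may be empty. These two words are consecutive in the reflected binary Gray code. Interpret the $j$th Gray word, counting from zero, as $j/(2^\ell-1)$. The input $0$ gives $00\cdots0$, which represents $0$. The input $1$ gives $10\cdots0$, which represents $1$.

Thus all but at most $3p$ readers obtain points of a common face of $\Sigma_3$, at mutual distance at most $1/(2^\ell-1)$. Call these readers *good*.

**Step 4: merging three rays into two.** Boolean gates and shifts of Boolean vectors extend to continuous gates that are exact under noise $\beta$. Using them, let each reader, at coordinate $g$, evaluate $\Theta$ to ten binary places on its point shifted by $-g$. Let it also write $\lfloor Nh\rfloor$ on a marked group of wires.

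A last gate reads the ten-place values $t_{c,g}$, where $c$ indexes the readers, and forms
$$\zeta=\operatorname*{average}_{c,g}\ \exp\big(2\pi i\,(t_{c,g}+g/p)\big).$$
Suppose no singleton is displayed. By (6) and the choice of $\ell$, all terms from good readers are within angle $0.1$ of one direction. They make up at least $90\%$ of the terms, so $|\zeta|\ge1/2$.

A shift of the gate's inputs multiplies $\zeta$ by $e^{2\pi i/p}$. The space $\Sigma_2$ is path-connected. A path from a point to its shift, together with the shifts of this path, defines a $\mathbb Z_p$-equivariant map $\chi$ from the unit circle to $\Sigma_2$. Let the gate output
$$\min(1,2|\zeta|)\,\chi(\zeta/|\zeta|),$$
with value zero at $\zeta=0$. This is always a pair of rays, and it lies in $\Sigma_2$ when $|\zeta|\ge1/2$.

**Step 5: many inputs.** Turn each input $v$ into the ray with coordinates
$$\operatorname{cl}\big(2(v_g-\max_{g'\ne g}v_{g'})\big).$$
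This preserves basis vectors, even with noise. Start with the pair $(0,0)$ and merge in these rays one at a time, using Steps 3 and 4. From the first basis vector onwards, the pair lies in $\Sigma_2$ unless a singleton is displayed. ∎

The next lemma turns this cyclic asymmetry into an asymmetry among $b$ objects. For $b\le k$ with $p\mid b$, consider ordered $p$-tuples of distinct elements of $[b]$. The group $\mathbb Z_p$ acts freely on them by rotation. Let $\mathcal K_b$ be the set of pairs of real functions on these tuples whose restriction to each rotation orbit lies in $\Sigma_2$.

**Lemma 9.** There are $m$ and $\beta>0$, depending only on $k$ and $p$, with the following property. For each such $b$, there are continuous $S_b$-equivariant maps $\psi_1,\dots,\psi_m$ from pairs of functions to $\mathbb R^b$. At every point within $\beta$ of $\mathcal K_b$, some $\psi_j$ has two coordinates differing by at least $1$.

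*Proof.* Let $t\in\mathcal K_b$. A permutation of order $p$ has a $p$-cycle, so it rotates some tuple. If it fixed $t$, both functions would be constant on that rotation orbit, which is impossible in $\Sigma_2$.

By Cauchy's theorem, the stabiliser of $t$ therefore has order prime to $p$. Since $p\mid b$, it is not transitive on $[b]$. So it fixes a nonconstant vector $v\in\{0,2\}^b$.

Take a continuous function $\varphi$ equal to $1$ at $t$ and to $0$ on the rest of its $S_b$-orbit. Then
$$\psi(t')=\sum_{\sigma\in S_b}\varphi(\sigma^{-1}t')\,\sigma v$$
is equivariant, and $\psi(t)$ is a positive integer multiple of $v$. So $\psi$ works on a neighbourhood of $t$. Compactness of $\mathcal K_b$ finishes the proof. ∎

Fix $m$, and fix $\beta$ small enough for both lemmas. Neither depends on $D$.

## 6. Running the circuit among families

A *structure* $\mathcal S$ is a collection of disjoint subsets of $[k]$, called *clans*. Each clan is partitioned into *families*, whose number is a positive multiple of $p$. A *tuple* $o=(F_0,\dots,F_{p-1})$ consists of distinct families of one clan $B$.

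Given a source $x$, define
$$V_o=\Big(x_{i_0}(F_0)\cdots x_{i_{p-1}}(F_{p-1})\ \pi_Bx_j\Big)_{i_0,\dots,i_{p-1},j\in I},\qquad \operatorname{Enc}(t)=\sum_ot_oV_o .$$

Fix an exact row, and let $i(a)$ be its index with $x_{i(a)}=e_a$. For thieves $a_0,\dots,a_{p-1}$, consider the component of $\operatorname{Enc}(t)$ with $i_g=i(a_g)$ and $j=i(a_0)$. It equals
$$t_o\,(e_{a_0}-u_B) \tag{7}$$
if the families of these thieves form a tuple $o$. Otherwise it is zero.

Put $\xi^i_o=x_i(F_0)$, and define the *reference*
$$\operatorname{Ref}(x,\mathcal S)=(\operatorname{Enc}(\xi^i))_{i\in I}.$$
A partition $P$ *splits* a clan $B$ if $B$ lies in no single class. If $P$ does not split $B$, the range of $\pi_B$ lies in $W_P$.

**Lemma 10.** Suppose $x,x'$ have an identical exact row and
$$\operatorname{Ref}(x,\mathcal S)\equiv\operatorname{Ref}(x',\mathcal S')\pmod{W_P}.$$
Then $\mathcal S$ and $\mathcal S'$ have the same clans split by $P$, with the same families. For the tuples of these clans, $V_o\equiv V'_o\pmod{W_P}$.

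*Proof.* For $a\in B$, the vector $e_a-u_B$ lies outside $W_P$ exactly when $P$ splits $B$. Apply (7) to $t=\xi^{i(a_0)}$. It shows that the reference modulo $W_P$ determines which $p$-tuples of thieves lie in distinct families of one split clan.

Join two thieves if they occur together in such a $p$-tuple. The split clans are the nontrivial components of this graph. Each is complete multipartite, and its parts are the families.

Next, (7) applied to $\xi^i$ determines $x_i(F)$ for each of these families. Finally, the component of $\operatorname{Enc}(\xi^{i(a_0)})$ with $i_g=i(a_g)$ and arbitrary $j$ determines $\pi_Bx_j$ modulo $W_P$. ∎

A gate acts on functions of tuples by acting on each rotation orbit separately. Say that a tuple of signals *holds* $t$ if all $t_o\in[0,1]$ and the signals are within $\delta$ of $\operatorname{Enc}(t)$.

**Lemma 11.** There are $\delta,\eta\in(0,0.1]$, a module for each gate $\Phi$ of Lemma 8, and a *test module*, with the following property.

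Suppose the equations of one of these modules hold to within a small enough $\varepsilon$, and at most $D$ of its blocks are overfull. Suppose its first inputs are within $\eta$ of a source $x$ and of $\operatorname{Ref}(x,\mathcal S)$, and its remaining inputs hold $t=(t^1,t^2,\dots)$. Then, for some $\hat t$ within $\beta$ of $t$:

- the outputs of the gate module hold $\Phi(\hat t)$;
- the $j$th output of the test module, for $j\le m$, is within $\delta$ of
$$\sum_{B}\pi_B\Big(\sum_{F\text{ family of }B}\psi_j(\hat t|_B)_F\,\mathbf 1_F\Big). \tag{8}$$

*Proof.* We define a decoder and check that decoding followed by either operation is top-down.

Say that $E$ *divides* $B$ if $\emptyset\ne E\cap B\ne B$. If $E$ does not divide the clan of $o$, then $V_o(E)=0$. The remaining vectors $V_o(E)$ are linearly independent by (7), because $(e_{a_0}-u_B)(E)\ne0$.

For an array $y$, project $y(E)$ orthogonally onto the span of these vectors, and let $\lambda_{E,o}(y)$ be the coefficient of $V_o(E)$. This is linear in $y$ and continuous in $x$, and
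$$\lambda_{E,o}(\operatorname{Enc}(t))=t_o.$$
By compactness, these functionals have norm at most a constant $\Lambda$. Put $\delta=\min(\beta/\Lambda,\,0.1)$.

For a tuple $o$ of a clan $B$, define $\hat t_o$ as the weighted average of $\lambda_{E,o}(y)$ over the pairs $(E,C)$ such that $B\subseteq C$ and $E$ divides $B$. Use the weights $w(E,C)$. Their sum is at least $1$, because in any hierarchy the smallest member containing $B$ has a child dividing $B$. So $\hat t$ is continuous. If $y$ holds $t$, then $|\hat t-t|\le\beta$ for every $w$.

Let $Z$ consist of all states $(x,\operatorname{Ref}(x,\mathcal S),y^1,y^2,\dots,w)$, with the $y^j$ in a fixed large ball. By Lemma 10 for the partition into singletons, a state determines $\mathcal S$. Thus $Z$ is a finite disjoint union of compact sets, one for each structure. The functions $\operatorname{Enc}(\Phi(\hat t))$ and (8) are continuous and equivariant on $Z$.

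Suppose two states agree above $P$. Unsplit clans contribute zero modulo $W_P$. By Lemma 10, the split clans coincide, and their vectors $V_o$ are congruent. It remains to show that their decoded values coincide.

Let $B$ be split, and let $(E,C)$ have positive weight in its decoder in either state. Since $C\supseteq B$, fact (L) shows that $E$ is a union of classes. Hence $w(E,C)=w'(E,C)$ and $y(E)=y'(E)$. Every clan divided by $E$ is split by $P$, so the vectors $V_o(E)$ also coincide. Thus $\hat t_o=\hat t'_o$.

Both functions are therefore top-down. Apply Lemma 7 and then Lemma 6, each with accuracy $\delta/2$. ∎

### Choosing the structure

Let $p^\nu$ be the largest power of $p$ dividing $k$. For $w\in\mathcal D$, the sets with $w(A)=1$ form a hierarchy $\mathcal T(w)$. Call a member *critical* if it is maximal among the members having a child whose size is not divisible by $p^\nu$.

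Critical sets exist, because singletons have size $1$. They are disjoint. Their sizes are divisible by $p^\nu$, by maximality.

Let $\mathcal S(w)$ consist of the critical sets whose number of children is divisible by $p$, with their children as families. Put
$$\operatorname{Imb}(w)=\sum_{B\text{ critical}}\pi_B\Big(\sum_{A\text{ child of }B}|A|\,\mathbf 1_A\Big).$$
If all children of a critical set have equal size, their number is divisible by $p$. Therefore
$$\mathcal S(w)=\emptyset\ \Longrightarrow\ |\operatorname{Imb}(w)|\ge1/2. \tag{9}$$

**Lemma 12.** For every $\eta>0$ there is a module with $2^k$ groups of outputs and the following property. Suppose its equations hold to within a small enough $\varepsilon$, at most $D$ of its blocks are overfull, and its input is close enough to a source $x$. Then, for some $w^*\in\mathcal D$, one group is within $\eta$ of
$$\big(\operatorname{Ref}(x,\mathcal S(w^*)),\ \operatorname{Imb}(w^*)\big).$$

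*Proof.* Let $Z_\gamma$ be the compact set of states $(x,w)$ in which every $w(A)$ lies in $[0,1-\gamma]\cup\{1\}$. On $Z_\gamma$, the hierarchy $\mathcal T(w)$ is locally constant. So the displayed function is continuous and equivariant there.

It is also top-down. If two states agree above $P$, then $\mathcal T(w)$ and $\mathcal T(w')$ contain all classes and the same unions of classes. By (L), their critical sets split by $P$ coincide, and so do the children of these sets. All of them are unions of classes. So the numbers $x_i(F)$ agree, and the vectors $\pi_Bx_j$ are congruent modulo $W_P$. The other critical sets contribute zero modulo $W_P$.

Put $\gamma_1=1/2$. For $l=1,\dots,2^k$, apply Lemma 7 on $Z_{\gamma_l/2}$ with accuracy $\eta/2$. This gives a program $\Gamma_l$ and a tolerance $\eta_l$. Set
$$\gamma_{l+1}=2^{-k-1}\min(\gamma_l,\eta_l).$$
Implement all the $\Gamma_l$ in one module with accuracy $\eta/2$. Let $w$ be the distribution given by Lemma 6.

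There are fewer than $2^k$ numbers $1-w(A)$, so some interval $[\gamma_{l+1},\gamma_l)$ contains none of them. Obtain $w^*$ by conditioning $w$ on containing every $A$ with $1-w(A)<\gamma_{l+1}$. This changes each probability by at most
$$2^k\gamma_{l+1}=\min(\gamma_l,\eta_l)/2.$$
Hence $(x,w^*)\in Z_{\gamma_l/2}$, and group $l$ has the required value. ∎

## 7. Proof of Proposition 3

Set
$$D=(k-1)\,2^k(m+1).$$
This is not circular, because $m$ does not depend on $D$. Take $\delta,\eta$ from Lemma 11, and take the circuit of Lemma 8 with inputs indexed by $I$.

**The instance.** It has four parts.

1. There are $2D+1$ frames. For $i\in I$, let $\tilde x_i=u+k\langle\mathbf 1_{\text{slot }i}\rangle$ be the probability vector of shares of slot $i$.
2. The module of Lemma 12 reads $\tilde x$.
3. For each of its $2^k$ output groups, there is a copy of the circuit built from gate modules, followed by a test module. These modules all read $\tilde x$ and the group's reference. The circuit inputs are the components of that reference intended to equal $\operatorname{Enc}(\xi^i)$.
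4. For each group, $m+1$ *test equations* set its $\operatorname{Imb}$ output and its $m$ test outputs to zero. These equations have no blocks of their own.

There are finitely many module types. Their output step functions do not depend on their inputs, so a single constant bounds the $L^1$ norms of all input signals. With this bound, we fix the coefficients of the equations, and then a sufficiently small constant $\varepsilon<0.1$. The instance is computable in polynomial time and has the form stated in Proposition 3.

**Few blocks are overfull.** Consider an $\varepsilon$-solution. Every block contains at least its quota of cuts. The total budget exceeds the sum of the quotas by $k-1$ times the number of test equations, which is $D$. So at most $D$ blocks are overfull. In particular, at least $D+1$ of the initial frames have exactly $k-1$ cuts, and $\tilde x$ is within $O(\varepsilon)$ of a source $x$.

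**One circuit runs correctly.** By Lemma 12, some group approximates $\operatorname{Ref}(x,\mathcal S)$ and $\operatorname{Imb}(w^*)$, where $\mathcal S=\mathcal S(w^*)$. Its first test equation and (9) show that $\mathcal S$ is nonempty. We may assume $\eta\le\delta$, so the inputs of this group's circuit hold the functions $\xi^i$.

By Lemma 11 and induction along the circuit, its wires hold functions that form a $\beta$-evaluation on every rotation orbit of tuples. On the orbit of $(F_0,\dots,F_{p-1})$, input $i$ is $(x_i(F_g))_g$. This is a basis vector when $i=i(a)$ for some $a\in F_0$. So Lemma 8 applies on every orbit.

**A singleton is displayed.** Suppose no marked group displays a singleton. Then, on each clan with $b$ families, the circuit outputs lie in $\mathcal K_b$. Clans are disjoint, so by Lemma 9 one of the vectors (8) has norm at least $1/2$. The corresponding test output has norm at least $1/2-\delta>\varepsilon$. This contradicts its test equation.

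**The singleton can be recovered.** Let it be displayed at the tuple $o$ of clan $B$. Since $|e_a-u_B|\ge1/2$ for $a\in B$, formula (7) shows that each of its bits is recovered by comparing the norm of one fixed signal component with $1/4$. There are only constantly many marked groups and components. Try them all, and check each candidate with the given partition circuit. This finds a singleton in polynomial time. ∎

This proves Proposition 3, and with it Theorem 1 and Corollary 2.

## References

1. N. Alon. Splitting necklaces. *Advances in Mathematics* 63 (1987), 247–253.
2. C. Papadimitriou. On the complexity of the parity argument and other inefficient proofs of existence. *Journal of Computer and System Sciences* 48 (1994).
3. A. Filos-Ratsikas and P. Goldberg. Consensus halving is PPA-complete, arXiv:1711.04503; The complexity of splitting necklaces and bisecting ham sandwiches, arXiv:1805.12559.
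4. A. Filos-Ratsikas, A. Hollender, K. Sotiraki and M. Zampetakis. Consensus-halving: does it ever get easier? arXiv:2002.11437.
5. A. Deligkas, J. Fearnley, A. Hollender and T. Melissourgos. Constant inapproximability for PPA. arXiv:2201.10011.
6. A. Filos-Ratsikas, A. Hollender, K. Sotiraki and M. Zampetakis. A topological characterization of modulo-$p$ arguments and implications for necklace splitting. arXiv:2003.11974.
7. A. Hollender. The classes PPA-$k$: existence from arguments modulo $k$. *Theoretical Computer Science* 885 (2021), 15–29. arXiv:1912.03729.
8. M. Göös, P. Kamath, K. Sotiraki and M. Zampetakis. On the complexity of modulo-$q$ arguments and the Chevalley–Warning theorem. CCC 2020.
9. E. Segal-Halevi and S. Nitzan. Fair cake-cutting among families. *Social Choice and Welfare* (2019); first posted on arXiv in 2015.
10. C. Daskalakis, P. Goldberg and C. Papadimitriou. The complexity of computing a Nash equilibrium. *SIAM Journal on Computing* 39 (2009).
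11. S. Friedrichs, M. Függer and C. Lenzen. Metastability-containing circuits. *IEEE Transactions on Computers* 67 (2018).
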